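\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ra}{\rightarrow}
\newcommand{\Proof}{{\it Proof. }}
\newcommand{\QED}{{\hfill $Q.E.D.$}\medskip}
\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{oss}[teo]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\e}{\epsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Td}{\mathrm{Td}}

\begin{document}

\title{Aspherical fibrations with finite monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a family of aspherical projective manifolds with semiample canonical bundle, over a complete curve, is isotrivial if and only if its monodromy in the outer automorphism group of the fundamental group is finite. No curvature or hyperbolicity assumption is made.

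For aspherical surfaces of general type we prove the same over every algebraic curve. Hence such a surface is rigid, and defined over a number field, as soon as its fundamental group has finitely many outer automorphisms.

Both results come from a topological formula for the canonical class of a fibration which retracts onto a fibre.
\end{abstract}

\maketitle

\section{Introduction}

Much of the geometry of a fibration over a curve can be read from fundamental groups. By work of Siu, Beauville and Catanese, the fundamental group of a compact K\"ahler manifold detects its pencils of genus at least $2$. In \cite{cat03} Catanese showed that it also detects their multiple fibres, and he obtained restrictions on the monodromy (see \cite{ara} for further ones). For surfaces fibred in curves, the topology moreover decides whether the moduli of the fibres vary \cite{cat00}.

We study this last question for fibres of any dimension. The natural fibres to consider are the aspherical ones, whose homotopy type is determined by the fundamental group. For curves and for abelian varieties it is classical that finite monodromy forces constant moduli: one combines the theorem of the fixed part \cite{del} with Torelli's theorem. For a general aspherical manifold no Torelli theorem is available. The rigidity theorems proved with harmonic maps, such as those of Siu \cite{siu} and Zheng \cite{zhe}, need a sign for the curvature (see \cite{cy} for an account).

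We show that asphericity alone is enough.

\medskip
{\bf Theorem 6.4.} {\em A family of aspherical projective manifolds with semiample canonical bundle over a complete curve $T$ is isotrivial if and only if its monodromy $\pi_1(T)\ra\Out(\pi_1(X))$, $X$ being a fibre, has finite image.}
\medskip

The canonical bundle of an aspherical projective manifold is nef. So semiampleness is automatic for manifolds of general type and in dimension at most $3$, and in general it is the assertion of the abundance conjecture.

For surfaces we can allow arbitrary degenerations.

\medskip
{\bf Theorem 7.3.} {\em A family of aspherical surfaces of general type over any smooth algebraic curve is isotrivial if and only if its monodromy is finite.}

\medskip
{\bf Corollary 7.4.} {\em Let $G$ be a group with $\Out(G)$ finite. There are only finitely many aspherical surfaces of general type with fundamental group $G$. Each of them is rigid and is defined over a number field.}
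\medskip

This gives a purely group-theoretic criterion for the rigidity studied in \cite{bc}. We do not settle the case of fibres of dimension at least $3$ over an open curve.

The main new result behind these statements is the following formula, which holds in every dimension and allows singular fibres.

\medskip
{\bf Theorem 5.5.} {\em Let $f:Y\ra T$ be a fibration, and let $r:Y\ra X$ be a continuous retraction onto a smooth fibre. Assume that some K\"ahler class of $Y$ vanishes on $\pi_2(X)$. Then
$$K_{Y/T}=r^*K_X+V\quad\text{in }H^2(Y,\R),$$
where $V$ is vertical and $(r,f)_*V=0$.}
\medskip

To prove it, we twist the Dolbeault operators of $Y$ and of $X\times T$ by Hilbert bundles with curvature of size $\e$. As $\e\ra0$ these bundles become flat, and Hodge theory identifies the holomorphic forms on the two sides. The optimal Ohsawa--Takegoshi theorem then shows that the two indices are exactly equal for small $\e$. They are polynomials in $\e$, and one coefficient gives the formula.

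Several of the tools are borrowed. The twisting is Gromov's \cite{gro}. It was applied to higher signatures in \cite{mat} and \cite{hs}, and the passage to a flat limit appears in \cite{hs}. Higher Todd genera are studied in \cite{ros}, and the multiplicativity of ordinary Hodge genera under trivial monodromy in \cite{clms}. Obtaining flat sections from the equality case of the extension theorem is an idea from \cite{cp} and \cite{hps}.

\section{Notation}

\begin{itemize}
\item A manifold is {\bf aspherical} if its universal covering is contractible. Its fundamental group is then torsion free.
\item A {\bf fibration} $f:Y\ra T$ is a surjective morphism with connected fibres from a projective manifold of dimension $n+1\geq2$ to a smooth complete curve. We write $X_t$ for the fibres, $F$ for their class, and $K_{Y/T}=K_Y-f^*K_T$. A class is {\bf vertical} if it is a real combination of components of fibres.
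\item A {\bf family} is a smooth projective morphism with connected fibres. It is {\bf isotrivial} if it becomes a product after a finite surjective base change. An isotrivial family clearly has finite monodromy.
\item Curvature means Chern form, and $dd^c=\frac{i}{2\pi}\partial\db$.
\item For $m$-forms with values in a Hermitian bundle, on a manifold of complex dimension $m$, we set $(s,s')=\int i^{m^2}s\wedge\overline{s'}$. On $(m,0)$-forms this is the $L^2$ product.
\end{itemize}

\section{Almost flat bundles}

Let $W$ be a compact K\"ahler manifold of dimension $m$ and $\hat W\ra W$ a Galois covering with group $\Gamma$. Let $\Xi$ be a closed real $2$-form on $W$, not necessarily of type $(1,1)$. Assume that $\Xi=d\beta$ on $\hat W$, and that $g^*\beta-\beta$ is exact for every $g\in\Gamma$.

Let $L_\e$ be the trivial Hermitian line bundle on $\hat W$ with connection $d-2\pi i\e\beta$. Taking the $\ell^2$ sum along the fibres of $\hat W\ra W$, we get a Hilbert bundle $E_\e$ on $W$ with a unitary connection of curvature $\e\,\Xi\cdot\mathrm{id}$. The $L^2$ sections of $E_\e$ are the $L^2$ sections of $L_\e$.

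The group $\Gamma$ acts projectively on $L_\e$, and closed invariant spaces of $L^2$ sections have a von Neumann dimension $\dim_\Gamma$. Two such spaces have the same dimension if there is a bounded equivariant injection with dense range from one to the other. We use the following form of Atiyah's index theorem (\cite[\S2.3]{gro}, \cite{mat}).

\begin{teo}\label{index}
Let $N$ be a Hermitian holomorphic line bundle on $W$. Let $\DD=\db+\db^*$ act on $\bigoplus_q\Lambda^{m,q}\otimes N\otimes E_\e$, and let $\DD^+,\DD^-$ be its restrictions to even and odd $q$. Then
$$\dim_\Gamma\ker\DD^+-\dim_\Gamma\ker\DD^-=\int_W\Td(W)\,e^{K_W+N+\e[\Xi]}.$$
\end{teo}

Now let $\e$ run through a sequence tending to $0$, and take all limits along a fixed free ultrafilter. On a good covering of $W$ the bundles $E_\e$ have unitary trivializations with scalar connection forms $-2\pi i\e\beta_a$. The transition functions are $U_{ab,\e}\,e^{2\pi i\e h_{ab}}$, where $U_{ab,\e}$ is a constant unitary operator and $\beta_a,h_{ab}$ are independent of $\e$. The ultraproducts of the $U_{ab,\e}$ therefore define a {\em flat} unitary Hilbert bundle $E$.

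\begin{df}
A sequence of $E_\e$-valued forms on an open set is {\bf bounded} if all their derivatives, including those of order $0$, are locally uniformly bounded. Its {\bf limit} is the $E$-valued form which it defines pointwise.
\end{df}

By Taylor's formula the limit is smooth. Taking limits commutes with differentiation, with restriction to submanifolds, and with integration of scalar products over compact sets. In the trivializations above, $\db$ and $\DD$ have scalar coefficients, so the elliptic estimates hold uniformly in $\e$. In particular, a sequence of solutions of $\DD s=0$ with bounded $L^2$ norms is bounded.

\section{The fixed part}

In this section and the next, $f:Y\ra T$ is a fibration, $X=X_{t_0}$ is a smooth fibre, and $r:Y\ra X$ is a retraction, which we may take smooth. Set
$$Z=X\times T,\qquad \phi=(r,f):Y\ra Z.$$
The restriction of $r$ to every smooth fibre is a homotopy equivalence, and $\phi$ has degree $1$.

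\begin{lem}\label{vertical}
For $x\in H^2(Y,\R)$, the class $x-\phi^*\phi_*x$ is vertical.
\end{lem}

\Proof
Over the set of regular values of $f$, the map $\phi$ is proper of degree $1$ and is a homotopy equivalence. So there $\phi^*$ is an isomorphism with inverse $\phi_*$. The class in question thus vanishes outside the singular fibres.
\QED

\begin{lem}\label{harm}
Let $\tilde\rho$ be a closed $n$-form on $Y$ with values in a flat unitary Hilbert bundle, and assume that its restriction $\rho$ to a smooth fibre $X_t$ is holomorphic. Then the harmonic projection $\zeta$ of $\tilde\rho$ is a $C^\infty$ limit of forms cohomologous to $\tilde\rho$. Its components $\zeta^{p,q}$ are closed, and
$$\zeta^{n,0}|_{X_t}=\rho,\qquad \zeta^{0,n}|_{X_t}=0.$$
\end{lem}

\Proof
The forms $e^{-u\Delta}\tilde\rho$ are cohomologous to $\tilde\rho$. By the spectral theorem and elliptic estimates they converge smoothly to $\zeta$ as $u\ra\infty$. By the K\"ahler identities each $\zeta^{p,q}$ is harmonic. The harmonic projection of $\zeta|_{X_t}$ is $\rho$. This projection preserves types, and closed forms of type $(n,0)$ or $(0,n)$ are harmonic. This gives the last assertion.
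\QED

Let $E_0$ be a flat unitary Hilbert bundle on $X$. For $\sigma\in H^0(X,K_X\otimes E_0)$, let $\tau_\sigma$ be the form $\zeta^{n,0}$ obtained from $r^*\sigma$. It is a closed holomorphic $n$-form on $Y$ extending $\sigma$.

\begin{lem}\label{fixed}
For each regular value $t$, the map $I_t:\sigma\mapsto\tau_\sigma|_{X_t}$ is a unitary isomorphism
$$H^0(X,K_X\otimes E_0)\ra H^0(X_t,K_{X_t}\otimes r^*E_0).$$
\end{lem}

\Proof
If $\tau$ is a closed holomorphic $n$-form, then $\tau\wedge\bar\tau$ is closed, so $\tau$ has the same norm on all smooth fibres. Hence $I_t$ is isometric.

Composing $r$ with a homotopy inverse of $r|_{X_t}$ gives, after a homotopy, a retraction onto $X_t$, under which $r^*E_0$ is the pull back of its restriction. So by Lemma \ref{harm} every $\rho$ in the target extends to a closed holomorphic form $\tau$. For $\sigma=\tau|_X$, the form $\tau-\tau_\sigma$ has norm $0$ on $X$, hence on $X_t$.
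\QED

Let now $E$ be a flat unitary Hilbert bundle on $Z$. Applying the lemma to $E_0=E|_{X\times\{t\}}$ defines $I_t$ canonically. Over a disc $D\subset T$ the bundle $E$ is pulled back from one $E_0$.

Let $s$ be a holomorphic $\phi^*E$-valued $(n+1)$-form on $f^{-1}(D)$. Write $s=dt\wedge s_t$ along the smooth fibres, and put $\hat s_t=I_t^{-1}s_t$. For each $\sigma$, the $(1,0)$-form $(\hat s_t,\sigma)\,dt$ is the fibre integral of the closed form $i^{n^2}s\wedge\bar\tau_\sigma$. So $\hat s_t$ is holomorphic in $t$. It is locally square integrable, and therefore extends across the critical values.

Setting $\hat s=dt\wedge\hat s_t$ we obtain, for each Hermitian line bundle $M$ on $T$, an isometry
\begin{equation}\label{hat}
H^0(Y,K_Y\otimes M\otimes\phi^*E)\ra H^0(Z,K_Z\otimes M\otimes E),\qquad s\mapsto\hat s.
\end{equation}

\section{The canonical class}

Assume now that $\omega$ is a K\"ahler form on $Y$ such that $\alpha=[\omega]|_X$ vanishes on $\pi_2(X)$. Fix a line bundle $M$ on $T$ with positive curvature $\vartheta$, and a class
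$$\xi=\alpha+\eta\in H^2(Z,\R),\qquad \eta\in H^1(T,\R)\otimes H^1(X,\R).$$
The class $\xi$ vanishes on the universal covering of $Z$. A representative $\Xi$ thus gives bundles $E_\e$ on $Z$, with flat limit $E$. We keep the same names for their pull backs to $Y$.

We first choose a good connection on $Y$. By Lemma \ref{vertical} applied to $[\omega]$,
$$\phi^*\xi=[\omega]+\sum a_j[C_j]+[\nu],\qquad \nu=\sum f^*\theta_k\wedge\theta'_k+c\,f^*\vartheta.$$
Here the $C_j$ are the components of the singular fibres, and $\theta_k,\theta'_k$ are closed real $1$-forms on $T$ and $Y$. After changing $c$ we may assume $a_j\geq0$.

Let $z_j$ be the canonical section of $\mathcal O(C_j)$, and give this bundle a Hermitian metric with curvature $R_j$. For $\lambda>0$ put
$$\Theta=\sum a_j\big(R_j+dd^c\log(|z_j|^2+\lambda)\big),\qquad
\psi=\sum a_j\log\frac{|z_j|^2}{|z_j|^2+\lambda}.$$
Then $\psi\leq0$, and $\Theta+dd^c\psi=0$ outside the singular fibres. Moreover
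$$\Theta\geq\sum a_j\frac{\lambda}{|z_j|^2+\lambda}R_j\geq-\chi_\lambda\,\omega,$$
where the functions $\chi_\lambda\geq0$ are uniformly bounded and tend to $0$ almost everywhere as $\lambda\ra0$.

The form $\Omega=\omega+\Theta+\nu$ equals $\phi^*\Xi+db$ for some $1$-form $b$. Adding $-2\pi i\e b$ to the connection, we give $E_\e$ the curvature $\e\,\Omega$ on $Y$. This does not change the flat limit.

Let $\DD_Y$ be the operator of Theorem \ref{index} for $N=f^*M$. For a form $v$ of type $(n+1,\bullet)$ set
$$\|v\|_T^2=\int_Y\langle[f^*\vartheta,\Lambda]v,v\rangle .$$
The integrand is the squared length of the contraction of $v$ with the pull back of a unit $(0,1)$-covector of $T$. So, for a $(0,1)$-form $\theta$ on $T$,
\begin{equation}\label{contr}
|\langle f^*\theta\wedge w,v\rangle_{L^2}|\leq C\sup|\theta|\;\|w\|\,\|v\|_T .
\end{equation}

\begin{lem}\label{gap}
For a suitable $\lambda$ there is a constant $C$ such that, for all small $\e>0$:
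\begin{itemize}
\item[1)] if $v$ has no component of type $(n+1,0)$, then
$$\|v\|_T^2+\e\|v\|^2\leq C\|\DD_Yv\|^2;$$
in particular $\ker\DD_Y^-=0$;
\item[2)] if $s\in\ker\DD_Y^+$ has norm $1$, and $s^0$ is its component of type $(n+1,0)$, then $\|s-s^0\|\leq C\sqrt\e$ and $\sup|\db s^0|\leq C\e^{2/3}$.
\end{itemize}
\end{lem}

\Proof
We have $\db^2=-2\pi i\e\,\nu^{0,2}\wedge$ and
$$\|\DD_Yv\|^2=\|\db v\|^2+\|\db^*v\|^2+2\,\mathrm{Re}\,\langle\db^2v,v\rangle .$$
The K\"ahler identities hold for every unitary connection. They bound the sum of the first two terms from below by
$2\pi\int\langle[f^*\vartheta+\e\Omega^{1,1},\Lambda]v,v\rangle$.
Every term of $\nu$ has a factor pulled back from $T$, so by (\ref{contr}) the terms involving $\nu$ are at most $C\e\|v\|\|v\|_T$ in absolute value. Hence
$$\frac1{2\pi}\|\DD_Yv\|^2\geq\|v\|_T^2+\e\|v\|^2-C\e\|v\|\|v\|_T-(n+1)\e\int\chi_\lambda|v|^2 .$$
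The inequalities of H\"older, Sobolev and G\aa rding give
$$\int\chi_\lambda|v|^2\leq C_0\|\chi_\lambda\|_{L^{n+1}}\big(\|v\|^2+\|\DD_Yv\|^2\big),$$
with $C_0$ independent of $\lambda$ as long as $\e\sup|\Omega|\leq1$. Fix $\lambda$ so that $(n+1)C_0\|\chi_\lambda\|_{L^{n+1}}\leq\frac14$. Then 1) follows for small $\e$.

In 2), let $s'=s-s^0$, and let $s^2$ be the component of type $(n+1,2)$. Then $\DD_Ys'=-\db s^0=\db^*s^2$, so
$$\|\db s^0\|^2=-\langle\db^2s^0,s^2\rangle\leq C\e\|s'\|_T\leq C'\e\|\db s^0\|$$
by (\ref{contr}) and 1). Thus $\|\db s^0\|=O(\e)$, and $\|s'\|=O(\sqrt\e)$ by 1). All derivatives of $s$ are uniformly bounded, so interpolation gives the estimate for $\sup|\db s^0|$.
\QED

Not every holomorphic $E$-valued form comes from the kernels of the $\DD_Y$. The next definition singles out those that do.

\begin{df}
For a regular value $t$, let $\cS_t\subset H^0(X_t,K_{X_t}\otimes E)$ be the space of limits of bounded sequences $\rho_\e$ of $E_\e$-valued $(n,0)$-forms on $X_t$ with $\|\db\rho_\e\|=o(\sqrt\e)$.
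\end{df}

A change of the connections by $O(\e)$ does not affect $\cS_t$. In particular $\cS_{t_0}$ is the same for $Y$ and for $Z$.

\begin{lem}\label{ext}
Let $D\subset T$ be a domain, identified with $\{|t|<1\}$ so that $0$ is a regular value. Let $\rho=I_0\sigma\in\cS_0$. Then there is a bounded sequence $w_\e$ of $E_\e$-valued $(n+1,0)$-forms on $f^{-1}(D)$, with limit $dt\wedge\tau_\sigma$, such that $\db w_\e=O(\e)$ locally uniformly.
\end{lem}

\Proof
The form $\nu$ is exact on $f^{-1}(D)$. So we can change the connection there, by a term which is locally $O(\e)$, to make its curvature $\e(\omega+\Theta)$. Then $L_\e$ is a holomorphic line bundle on the covering of $f^{-1}(D)$. Multiply its metric by $e^{-\e\psi}$. The new metric has curvature $\e\omega$ outside the singular fibres. It is at least as large as the old one, and on $X_0$ their ratio is $1+O(\e)$.

Let $\rho_\e$ be a sequence defining $\rho$. By H\"ormander's theorem on the covering of $X_0$, it differs from a holomorphic form by $O(\e^{-1/2}\|\db\rho_\e\|)=o(1)$ in $L^2$. So we may assume $\rho_\e$ holomorphic.

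We use the extension theorem with optimal constant (\cite{blo}, \cite{gz}). It says the following. Let $t$ be a holomorphic submersion from a Stein manifold to the unit disc, and let a line bundle with semipositive curvature be given. Then every holomorphic top form $\rho'$ on $\{t=0\}$, with values in this bundle and of finite norm, has a holomorphic extension $w'$, equal to $dt\wedge\rho'$ along $\{t=0\}$, with
$$\|w'\|^2\leq\|\rho'\|^2\int_Di\,dt\wedge d\bar t .$$

Remove from $f^{-1}(D)$ the singular fibres and a general very ample divisor. What remains is Stein, and so is its covering. The theorem gives an extension $w_\e$ of $\rho_\e$. Being $L^2$ for the old metric, it extends across the removed divisors.

The sequence $w_\e$ is bounded. Its limit $w$ is holomorphic, with $\hat w_0=\sigma$ and
$$\int_D\|\hat w_t\|^2\,i\,dt\wedge d\bar t\leq\|\sigma\|^2\int_Di\,dt\wedge d\bar t .$$
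Expanding $\hat w_t$ in a power series, we see that it is constant. So $w=dt\wedge\tau_\sigma$.
\QED

By Lemma \ref{gap}, the limit of a bounded sequence in the spaces $\ker\DD_Y^+$ lies in $H^0(Y,K_Y\otimes M\otimes E)$. Let $\mathcal K(Y)$ be the closure of the set of images of these limits under (\ref{hat}).

\begin{lem}\label{limits}
$\mathcal K(Y)$ consists of those $u\in H^0(Z,K_Z\otimes M\otimes E)$ whose Taylor coefficients at $t_0$ lie in the closure of $\cS_{t_0}$. In particular $\mathcal K(Y)=\mathcal K(Z)$.
\end{lem}

\Proof
Let $s$ be such a limit, and let $t$ be near $t_0$. By Lemma \ref{gap}, 2), we have $s_t\in\cS_t$. Apply Lemma \ref{ext} on a small disc centred at $t$ and containing $t_0$, and restrict the forms $w_\e$ to $X$. This shows that $\hat s_t\in\cS_{t_0}$, and proves one inclusion.

Conversely, let $u$ be as in the statement. Cover $T$ by finitely many discs $D_a$ with centre $t_0$, for instance neighbourhoods of arcs starting at $t_0$. Trivialize $M$ on each of them, and choose a subordinate partition of unity $\chi_a$.

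Given $\delta>0$, approximate $u$ within $\delta$, in $L^2$ over the support of $\chi_a$, by a polynomial $u_a$ in the coordinate of $D_a$ with coefficients in $\cS_{t_0}$. Lemma \ref{ext} gives bounded sequences $w_{a,\e}$ with $\db w_{a,\e}=O(\e)$, whose limits satisfy $\hat w_a=u_a$. For $w_\e=\sum\chi_aw_{a,\e}$ we have
$$\db w_\e=\sum_{a,b}\chi_b\,f^*\db\chi_a\wedge(w_{a,\e}-w_{b,\e})+O(\e).$$
Since the $I_t$ are isometries, the differences $w_{a,\e}-w_{b,\e}$ have norm at most $2\delta+o(1)$ where they occur. By (\ref{contr}) and Lemma \ref{gap}, 1), every odd form $v$ satisfies
$$|\langle w_\e,\DD_Yv\rangle|\leq(C\delta+o(1))\|v\|_T+O(\e)\|v\|\leq(C'\delta+o(1))\|\DD_Yv\|,$$
with $C,C'$ independent of $\delta$.

The forms $\DD_Yv$ are dense in the orthogonal complement of $\ker\DD_Y^+$. So $w_\e$ is within $C'\delta+o(1)$ of its projection to $\ker\DD_Y^+$. The limit $s$ of these projections satisfies $\|\hat s-u\|\leq C''\delta$. Hence $u\in\mathcal K(Y)$.

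The last assertion follows by applying the first to $Z\ra T$, with the projection as retraction.
\QED

\begin{teo}\label{formula}
Let $f:Y\ra T$ be a fibration, and let $r:Y\ra X$ be a continuous retraction onto a smooth fibre. Assume that some K\"ahler class of $Y$ vanishes on $\pi_2(X)$. Then $K_{Y/T}=r^*K_X+V$ in $H^2(Y,\R)$, where $V$ is vertical and $\phi_*V=0$.
\end{teo}

\Proof
Consider the pairing
$$B_\e(s,u)=(s^0,\phi^*u^0),\qquad s\in\ker\DD_Y^+,\quad u\in\ker\DD_Z^+ .$$
It is invariant, and it is bounded by the elliptic estimates. We claim that, for small $\e$, it has trivial kernel on both sides.

Suppose that along a sequence $\e\ra0$ there are unit vectors $s_\e$ in the left kernel. Their limit $s$ has norm $1$. By Lemma \ref{limits} there is a bounded sequence $u_\e\in\ker\DD_Z^+$ whose limit $u$ has $(\hat s,u)\neq0$. On a smooth fibre, $r^*\sigma$ and $\tau_\sigma$ have the same products with holomorphic $n$-forms. Hence
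$$0=\lim B_\e(s_\e,u_\e)=(s,\phi^*u)=(\hat s,u),$$
a contradiction. The right kernel is treated in the same way.

So the two kernels have the same dimension. Theorem \ref{index} and Lemma \ref{gap}, 1) give
$$\int_Y\Td(Y)\,e^{K_Y+M+\e\phi^*\xi}=\int_Z\Td(Z)\,e^{K_Z+M+\e\xi}$$
for all small $\e>0$. Both sides are polynomials in $\e$. Comparing the coefficients of $\e^n$, we find
$$(\phi_*K_Y-K_Z)\cdot(\alpha+\eta)^n=0 .$$

By Lemma \ref{vertical} the class $\phi_*K_Y-K_Z$ vanishes on $X$. So it equals $aF+\eta'$, with $\eta'\in H^1(T)\otimes H^1(X)$, and
$$a\,F\alpha^n+n\,\eta'\eta\,\alpha^{n-1}=0\quad\text{for every }\eta .$$
Taking $\eta=0$ gives $a=0$. The hard Lefschetz theorem on $X$ then gives $\eta'=0$. Thus $\phi_*K_Y=K_Z$, and we conclude by Lemma \ref{vertical}.
\QED

\section{Families over a complete curve}

We pass from the canonical class to moduli by a theorem of Kawamata. Here $\kappa$ denotes Iitaka dimension.

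\begin{lem}\label{var}
Let $f:Y\ra T$ be a fibration whose smooth fibres $X$ have semiample canonical bundle and contain no rational curves. If $\kappa(K_{Y/T})\leq\kappa(K_X)$, then the smooth part of $f$ is isotrivial.
\end{lem}

\Proof
For fibres with a good minimal model, \cite[Theorem 1.1]{kaw85} gives $\kappa(K_{Y/T})\geq\kappa(K_X)+\mathrm{Var}(f)$. So $\mathrm{Var}(f)=0$. After a finite base change, $Y$ is therefore birational over the base to the product of the base with a general fibre. Over the regular values, this map and its inverse are morphisms, because the fibres contain no rational curves.
\QED

\begin{teo}\label{retract}
Let $f:Y\ra T$ be a family over a complete curve, whose fibres have semiample canonical bundle. Assume that $Y$ retracts continuously onto a fibre $X$, and that some K\"ahler class of $Y$ vanishes on $\pi_2(X)$. Then $f$ is isotrivial.
\end{teo}

\Proof
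The fibres contain no rational curves. Vertical classes are multiples of $F$, so Theorem \ref{formula} gives $K_{Y/T}=r^*K_X$. Let $k=\kappa(K_X)$. Then $K_X^{k+1}=0$, hence $K_{Y/T}^{k+1}=0$.

The bundle $K_{Y/T}$ is nef, since it is relatively semiample and the direct images of its powers are nef \cite{kaw82}. So $\kappa(K_{Y/T})\leq k$, and Lemma \ref{var} applies.
\QED

To produce a retraction from the monodromy we need to control the centre.

\begin{lem}\label{centre}
Let $X$ be an aspherical compact K\"ahler manifold. Then the centre of $G=\pi_1(X)$ injects into $H_1(X,\R)$.
\end{lem}

\Proof
Let $z\neq1$ be central and zero in $H_1(X,\R)$. There is a homotopy $S^1\times X\ra X$ from the identity to itself whose tracks represent $z$. It defines a derivation $\iota$ of degree $-1$ of $H^*(X,\R)$, which vanishes on $H^1$. Let $\omega$ be a K\"ahler form and $n=\dim X$. Applying $\iota$ to $x\,\omega^n=0$ gives $x\,\omega^{n-1}\iota\omega=0$ for all $x\in H^1$. So $\iota\omega=0$ by hard Lefschetz.

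The covering $\hat X$ with fundamental group $\langle z\rangle$ has the homotopy type of a circle, so $\omega=d\beta$ on it. The period of $g^*\beta-\beta$ on $z$ is $\pm(\iota\omega)(g)=0$. Thus Section 3 applies, and it still does if we tensor $L_\e$ with the flat line bundle of holonomy $-1$ on $\hat X$.

The index in Theorem \ref{index}, for trivial $N$, is a nonzero polynomial in $\e$. By Nakano's inequality the kernel lies in degree $q=0$. So for small $\e>0$ there are holomorphic $E_\e$-valued $n$-forms of norm $1$. Their limit is a holomorphic form $\sigma\neq0$ with values in a flat unitary bundle on which $z$ acts by $-1$.

The homotopy above shows that $\sigma$ is cohomologous to $-\sigma$. So $\sigma$ is exact and harmonic, which is absurd.
\QED

\begin{teo}
A family of aspherical projective manifolds with semiample canonical bundle over a complete curve $T$ is isotrivial if and only if its monodromy $\pi_1(T)\ra\Out(\pi_1(X))$ has finite image.
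\end{teo}

\Proof
Assume that the monodromy is finite. After a base change it is trivial and $T$ has positive genus. With $G=\pi_1(X)$, we have an exact sequence
$$1\ra G\ra\pi_1(Y)\ra\pi_1(T)\ra1 .$$
The standard generators of $\pi_1(T)$ lift to elements $a_i,b_i$ which centralize $G$. Then $z=\prod[a_i,b_i]$ is central in $G$ and is zero in $H_1(Y,\R)$.

By the theorem of the fixed part \cite{del}, $H_1(X,\R)$ injects into $H_1(Y,\R)$. So $z=1$ by Lemma \ref{centre}, and $\pi_1(Y)=G\times\pi_1(T)$. Since $X$ is aspherical, the projection onto $G$ is induced by a retraction, and Theorem \ref{retract} applies.
\QED

\section{Families of surfaces over an open curve}

Two further points arise over an open curve. The retraction has to be extended across the singular fibres, and the class $V$ of Theorem \ref{formula} has to be controlled.

In this section $X$ is an aspherical surface of general type and $G=\pi_1(X)$. Then $K_X$ is ample, $\chi(\mathcal O_X)>0$ and $e(X)>0$. By Gottlieb's theorem \cite{got}, the last inequality implies that $G$ has trivial centre. So a family with trivial monodromy over an open curve $T^\circ$ has fundamental group $G\times\pi_1(T^\circ)$.

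\begin{lem}\label{merid}
Let $f:Y\ra T$ be a semistable fibration with smooth fibre $X$ and trivial monodromy over an open curve $T^\circ$ of regular values. Then the projection $p:\pi_1(f^{-1}T^\circ)\ra G$ factors through $\pi_1(Y)$.
\end{lem}

\Proof
We work over a small disc around a critical value. For a component $C$ of the central fibre of any model, let $g_C$ be the image under $p$ of a meridian of $C$. It is defined up to conjugacy, and we must show that $g_C=1$.

{\em Step 1: counting fixed points.} Take a smooth model whose central fibre has simple normal crossings. Let $C^\circ$ be the part of $C$ lying on no other component. A'Campo \cite{aca} constructs a geometric monodromy $h$ whose fixed set has one component for each $C$ of multiplicity $1$. This component has index $e(C^\circ)$, and its points trace meridians of $C$ in the mapping torus.

The sum of the indices of the fixed points which trace a given conjugacy class is a homotopy invariant \cite{jia}. Since $h$ is homotopic to the identity,
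\begin{equation}\label{nielsen}
\sum_{C\text{ of multiplicity }1}e(C^\circ)\,[g_C]=e(X)\,[1]
\end{equation}
in the free abelian group on the conjugacy classes of $G$.

{\em Step 2: the minimal model.} We apply (\ref{nielsen}) to a resolution of a relative minimal model $Y^m$ of $Y$. Recall its structure (\cite{kaw94}, \cite[Chapter 7]{km}). The central fibre is reduced. Each component $S$, with its double curve $D_S$, is a dlt pair with $K_S+D_S$ nef. The threefold is smooth, and the fibre has normal crossings, except at finitely many points of two kinds.

The first kind is the toric singularity $\{xy=0\}\subset\C^3/\frac1k(a,-a,1)$, on a double curve. We resolve it torically. Each fixed point of the torus then lies on at least two components of the fibre, so $e(C^\circ)=0$ for each exceptional $C$.

The second kind is a quotient singularity $x$ of some $S\setminus D_S$. Its Milnor fibre $M_x$ has finite fundamental group, a quotient of that of the link. As $G$ is torsion free, $p$ kills $\pi_1(M_x)$. So $[g_C]=[g_S]$ for each $C$ of multiplicity $1$ over $x$. By \cite{aca}, the sum of the corresponding $e(C^\circ)$ is the Lefschetz number of the monodromy of $M_x$.

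This monodromy is unipotent. Indeed, $H^2(M_x,\Q)$ is a summand of the vanishing cohomology, which lies in an exact sequence between $H^2(X,\Q)$ and $H^3$ of the central fibre, and the monodromy is trivial on both. So the Lefschetz number is $1+b_2(M_x)\geq1$.

Formula (\ref{nielsen}) therefore reads $\sum_Se_S[g_S]=e(X)[1]$, where
$$e_S\geq e(S\setminus D_S)\geq e_{orb}(S,D_S)\geq\tfrac13(K_S+D_S)^2\geq0 .$$
The third inequality is the orbifold Bogomolov--Miyaoka--Yau inequality for log canonical surfaces with nef, hence semiample, log canonical class \cite{lan}. We conclude that $g_S=1$ whenever $(K_S+D_S)^2>0$.

{\em Step 3: the canonical model.} These $S$ are the components which survive on the relative canonical model $Y^c$. So $p$ extends to the fundamental group of the smooth locus of $Y^c$. The singularities of $Y^c$ are canonical, so each point has a neighbourhood whose smooth locus has finite fundamental group \cite{bra}. Every $g_C$ thus has finite order, and is trivial.
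\QED

\begin{lem}\label{notbig}
Let $f:Y\ra T$ be a semistable fibration which admits a retraction $r$ onto the fibre $X$. Then $K_{Y/T}$ is not big.
\end{lem}

\Proof
Let $E_0$ be the flat bundle on $X$ with fibre $\ell^2(G)$. Since $G$ is infinite and $\chi(\mathcal O_X)>0$, Atiyah's index theorem gives a form $\sigma\in H^0(X,K_X\otimes E_0)$ of norm $1$. Let $\zeta$ be the harmonic projection of $r^*\sigma$, and set
$$\tau=\zeta^{2,0},\qquad \gamma=\tau\wedge\bar\tau .$$
Then $\gamma$ is a nonzero closed semipositive $(2,2)$-form on $Y$, so it has positive product with every big class. We show that $K_{Y/T}\cdot\gamma=0$.

Write $K_{Y/T}=r^*K_X+V$ as in Theorem \ref{formula}. This shows that the class $r^*K_X$ is of type $(1,1)$. Hence, for a $(1,1)$-form $k$ representing $K_X$,
$$r^*K_X\cdot\gamma=\int_Yr^*k\wedge\zeta\wedge\bar\tau=\int_Yr^*(k\wedge\sigma)\wedge\bar\tau=0 .$$

Let $C$ be a component of a singular fibre, and $d_C$ the degree of $r:C\ra X$. We claim that
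\begin{equation}\label{degree}
d_C\leq C\cdot\gamma .
\end{equation}
If $\pi_1(C)$ has trivial image in $G$, then $d_C=0$ and this is clear. Otherwise $r^*E_0$ has no nonzero parallel sections on $C$. We have
$$d_C=\int_C\zeta\wedge\bar\zeta=C\cdot\gamma+\int_C\zeta^{1,1}\wedge\overline{\zeta^{1,1}}+\int_C\zeta^{0,2}\wedge\overline{\zeta^{0,2}} .$$

The last integral is nonnegative on each component of the fibre. The sum over all components is the integral over $X$, which is $0$ by Lemma \ref{harm}. So the last integral vanishes.

In the middle integral we may replace the closed form $\zeta^{1,1}|_C$ by its harmonic projection. The trace of this projection is a parallel section, hence zero. So the projection is primitive, and the integral is nonpositive. This proves (\ref{degree}).

Both sides of (\ref{degree}) add up to $1$ over the components of a fibre, so equality holds for each $C$. Therefore
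$$V\cdot\gamma=V\cdot r^*[\mathrm{pt}]=\phi_*V\cdot[\mathrm{pt}\times T]=0 .$$
\QED

\begin{teo}\label{surfaces}
A family of aspherical surfaces of general type over any smooth algebraic curve is isotrivial if and only if its monodromy is finite.
\end{teo}

\Proof
Assume that the monodromy is finite. After a finite base change it is trivial, and the family has a semistable completion $Y\ra T$. By Lemma \ref{merid} and asphericity, $Y$ retracts onto a fibre. By Lemma \ref{notbig} we have $\kappa(K_{Y/T})\leq2$, so Lemma \ref{var} applies.
\QED

\begin{cor}
Let $G$ be a group with $\Out(G)$ finite. There are only finitely many aspherical surfaces of general type with fundamental group $G$. Each of them is rigid and is defined over a number field.
\end{cor}

\Proof
The group $G$ determines $e(X)$, and $0<K_X^2\leq3e(X)$. So these surfaces lie in finitely many connected components of the Hilbert schemes of smooth $5$-canonically embedded surfaces. All members of such a component are aspherical with fundamental group $G$. Any two of its points are joined by a chain of irreducible curves. By Theorem \ref{surfaces}, all its members are therefore isomorphic.

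This gives finiteness. It gives rigidity, because every small deformation of $X$ appears in the same component. Finally, each component is defined over $\bar\Q$, and so has a $\bar\Q$-point.
\QED

\begin{oss}
Rigid means here that all small deformations are isomorphic to $X$, as in \cite{bc}. We do not claim that $H^1(X,T_X)=0$.

The assumption $\dim X=2$ enters the proof of Theorem \ref{surfaces} through the positivity of the Euler numbers and of $\chi(\mathcal O_X)$, and through the sign of the middle integral in the proof of (\ref{degree}). Theorem \ref{formula} needs none of these.
\end{oss}

\end{document}
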